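# Uniform monodromy over curves of bounded gonality and the geometric Frey–Mazur conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a polarized variation of integral Hodge structure on a complex variety of any dimension. We prove that its pullbacks to curves of bounded gonality have only finitely many connected monodromy groups up to conjugacy, and uniformly open ℓ-adic monodromy. We deduce the analogues over complex function fields of the Frey–Mazur conjecture, the uniform isogeny conjecture and Coleman's conjecture, for abelian varieties of every dimension. We also deduce the analogue of Shafarevich's conjecture on Néron–Severi lattices of K3 surfaces. The starting point is that a nilpotent Higgs field defines a metric of uniformly negative curvature.

## 1. Introduction

Several conjectures predict uniformity over number fields of bounded degree (see [BT1], [Ré], [OSZ]).

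- *Frey–Mazur:* one sufficiently large torsion module determines the isogeny class.
- *Uniform isogeny:* isogenous abelian varieties of given dimension admit an isogeny of bounded degree.
- *Coleman:* abelian varieties of given dimension have finitely many possible endomorphism rings.
- *Shafarevich:* K3 surfaces have finitely many possible geometric Néron–Severi lattices.

Their geometric forms concern the function field $K$ of a complex curve. The degree is replaced by the *gonality* of $K$, its least degree over a subfield $\mathbb C(t)$.

### Previous results

Bakker and Tsimerman [BT1] proved the geometric Frey–Mazur conjecture for elliptic curves and prime level. They obtained a genus-dependent result for abelian surfaces with quaternionic multiplication [BT2]. Sajadi [Sa] recently treated semistable elliptic curves in any characteristic and at composite level, with a bound depending on the genus. In all these cases the moduli space is a curve.

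In higher dimension, uniform bounds were proved for full level structures [HT] and for torsion points in the presence of real multiplication [BT3]. Looper and Yap [LY] then bounded torsion for all abelian varieties with trivial trace; see also [U]. The finiteness theorems of Faltings [Fa] and Deligne [De2] are not uniform in the number of bad places. Moduli spaces of K3 surfaces of large degree are of general type [GHS], which excludes rational curves through a very general point.

Cadoret and Tamagawa [CT] proved gonality growth in ℓ-adic towers, and a uniform open image theorem, over a one-dimensional base. For bases of higher dimension, Brunebarbe [Br] treated full level structures. See [Ca] for conjectures about general towers.

### New results

An abelian variety $A/K$ extends to an abelian scheme over a smooth curve $U$ with function field $K$. Put $\pi=\pi_1(U)$, and let $V_A$ be the $\pi$-module $H_1(A_u,\mathbb Z)$. The Galois module $A[n]$ is $V_A/nV_A$.

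Call $A$ *nonunitary* if $V_A\otimes\mathbb C$ has no nonzero unitary subrepresentation. This holds for non-isotrivial elliptic curves, and more generally when the monodromy is Zariski dense in the symplectic group. It also holds if each $K$-simple factor of $A$ has a place that is not of potentially good reduction (Lemma 7.1).

**Theorem A.** *For all $g,d$ there is an integer $c\ge1$ with the following properties. Let $K$ have gonality at most $d$, and let $A,A'$ be abelian varieties over $K$ of dimension at most $g$.*

1. *For every $n$ and every Galois-equivariant homomorphism $\varphi:A[n]\to A'[n]$, the map $c\varphi$ is induced by an element of $\operatorname{Hom}_\pi(V_A,V_{A'})$.*
2. *(Frey–Mazur.) If $A[n]\cong A'[n]$ for some $n>c$, then $V_A\otimes\mathbb Q\cong V_{A'}\otimes\mathbb Q$. If moreover $A$ is nonunitary, then $A$ and $A'$ are $K$-isogenous.*
3. *(Coleman.) The ring $\operatorname{End}_\pi(V_A)$ belongs to a finite set of isomorphism classes depending only on $g,d$. If $A$ is nonunitary, this ring is $\operatorname{End}_K(A)$.*
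4. *(Uniform isogeny.) If $A$ is nonunitary and $K$-isogenous to $A'$, there is a $K$-isogeny $A\to A'$ of degree at most $c$.*

Some hypothesis is needed to pass from local systems to isogenies. Constant abelian varieties show this, as do Faltings's nonrigid families [Fa], in which $A$ varies continuously while $V_A$ stays fixed.

**Theorem B.** *For each $d$, only finitely many lattices occur as $\operatorname{NS}(X_{\overline K})$, where $K$ has gonality at most $d$ and $X/K$ is a non-isotrivial K3 surface.*

Both theorems follow from a general one. Let $\mathbb V$ be a polarizable variation of integral Hodge structure on a smooth variety $S$, with fibre $V$, and fix a prime $\ell$. We use the following notation.

- $\Gamma\subset\mathrm{GL}(V)$ is the monodromy group.
- $\mathfrak g\subset\operatorname{End}(V_{\mathbb Q})$ is the Lie algebra of its Zariski closure.
- $\Pi$ is the closure of $\Gamma$ in $\mathrm{GL}(V\otimes\mathbb Z_\ell)$.

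For a morphism $f:U\to S$, write $\Gamma_f,\mathfrak g_f,\Pi_f$ for the same objects attached to $f^*\mathbb V$. They are defined up to simultaneous $\Gamma$-conjugacy. For a Lie subalgebra $\mathfrak h\subset\operatorname{End}(V_{\mathbb Q})$ and $n\ge2$, put
$$\mathfrak h_\ell=\mathfrak h\otimes\mathbb Q_\ell,\qquad \mathfrak h^\circ=\mathfrak h_\ell\cap\operatorname{End}(V\otimes\mathbb Z_\ell),\qquad \mathfrak h(n)=\exp(\ell^n\mathfrak h^\circ).$$

**Theorem C.** *Fix $S,\mathbb V,\ell,d$. Let $f:U\to S$ range over all morphisms from curves of gonality at most $d$.*

1. *The algebras $\mathfrak g_f$ fall into finitely many $\Gamma$-conjugacy classes.*
2. *There is an $n$ such that $\Pi_f\supset\mathfrak g_f(n)$ for all $f$.*

No bound is imposed on the genus of $U$, its number of punctures, or the degree of $f$. To my knowledge, Theorem A in arbitrary dimension, Theorem B, and Theorem C for $\dim S>1$ are new. Theorem A(1), with $A$ a constant elliptic curve, recovers the torsion bound of [LY]. Our constants are ineffective, and Theorem C(2) makes no claim of uniformity in $\ell$.

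### Method

Hertling and Sevenheck [HS, §4] bound the curvature of a generalized Hodge metric by observing that a nilpotent matrix is uniformly far from being normal. Following Griffiths and Schmid, they deduce rigidity over $\mathbb C$ from the Ahlfors–Schwarz lemma. We use this argument in integrated form, which is an Arakelov inequality. It says that a rational curve has at least a fixed multiple of its degree in points with nontrivial local monodromy.

As in [HiS] and [LY], a positive proportion of these points have bounded contact with the boundary. On a finite cover, such points must lie on boundary components of small ramification index. In an ℓ-adic tower these components become rare, as in [CT]. Riemann–Roch then produces a divisor containing all the curves in question. That divisor lives on one fixed cover, so we can conclude by Noetherian induction.

To pass from one prime $\ell$ to all levels $n$, we use an isogeny that converts a congruence into information about an endomorphism ring. Arguments of this kind appear in [Ré] and [OSZ].

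## 2. Conventions and quoted results

Varieties are irreducible and quasi-projective over $\mathbb C$, and curves are smooth. A *variation* is a polarizable variation of pure Hodge structure on a local system of free $\mathbb Z$-modules. A *good compactification* is smooth and projective, with simple normal crossing boundary. Shrinking a smooth base to a dense Zariski open subset does not change the monodromy group, and we do this freely.

We use the following facts about a variation on a smooth variety $Y$.

**(F1)** The monodromy representation is semisimple, and $\mathfrak g$ is a semisimple Lie algebra. The Hodge components of a global flat section are flat [De1, §4.2], [Sch, §7]. The generic Mumford–Tate group normalizes $\mathfrak g$ [An]. Being connected, it preserves each of the finitely many ideals of $\mathfrak g$. Hence a $\Gamma$-stable ideal defines a subvariation of $\operatorname{End}\mathbb V$, and the vectors it kills form a subvariation of $\mathbb V$.

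**(F2)** Local monodromy is quasi-unipotent. A variation on a punctured disc with trivial monodromy extends across the puncture [Sch, §4].

**(F3)** The period map to the arithmetic quotient of the period domain is a dominant algebraic morphism $Y\to P$ to a variety, followed by a closed analytic immersion [BBT, Theorem 1.1].

**(F4)** Let $\omega$ be the Chern form of $\bigotimes_p\det F^p$ for the Hodge metric. On a good compactification with unipotent local monodromy, this bundle has an extension $\lambda$ such that $\deg\bar f^*\lambda=\int_Uf^*\omega$ for every curve $f:U\to Y$. Here $\bar f$ is the extension of $f$ to the complete curve. If the period map is generically immersive, then $\lambda$ is big. See [Gr], [CKS, §5], [BBT, §6].

**(F5)** The functor $H_1$ identifies abelian schemes over $Y$ with variations of type $\{(-1,0),(0,-1)\}$ [De1, 4.4.3].

We also use basic ℓ-adic Lie theory [DDMS]. Closed subgroups of $\mathrm{GL}_r(\mathbb Z_\ell)$ are analytic subgroups, and continuous surjections between them induce surjections of Lie algebras. Each $\mathfrak h(n)$ is a closed subgroup, with $\mathfrak h(n)/\mathfrak h(n+1)\cong\mathfrak h^\circ/\ell\mathfrak h^\circ$.

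Finally, $\operatorname{Lie}\Pi=\mathfrak g_\ell$. Indeed, $\operatorname{Lie}\Pi$ is normalized by $\Gamma$, so it is an ideal of $\mathfrak g_\ell$. The complementary ideal is centralized by a finite-index subgroup of $\Gamma$. It is therefore central, hence zero.

We write $\Pi^{(n)}$ for the kernel of $\Pi\to\mathrm{GL}(V/\ell^nV)$.

## 3. Negative curvature forces many punctures

A *rational curve* in $Y$ means a morphism $f:U\to Y$ with $U\subset\mathbb P^1$ dense and Zariski open. Let $\Sigma(f)\subset\mathbb P^1\setminus U$ be the set of points around which $f^*\mathbb V$ has nontrivial monodromy, and put $s(f)=|\Sigma(f)|$. If $\mathfrak g_f\ne0$, then $s(f)\ge3$, because otherwise $\Gamma_f$ would be cyclic, contrary to (F1).

**Proposition 3.1.** *Suppose the period map of $\mathbb V$ on $Y$ is generically immersive. Let $L$ be an ample divisor on a good compactification $\overline Y$. There are a constant $C$ and a proper closed subset $Z\subset Y$ such that*
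$$\deg\bar f^*L\le C\,s(f)$$
*for every rational curve $f$ with $\mathfrak g_f\neq0$ and $f(U)\not\subset Z$.*

*Proof.* A nilpotent normal matrix is zero. The nilpotent matrices of Hilbert–Schmidt norm one form a compact set. As in [HS, Lemma 4.2], there is therefore a $\kappa>0$, depending only on the rank, such that
$$\|[\Theta,\Theta^*]\|^2\ge\kappa\|\Theta\|^4\qquad\text{for every nilpotent }\Theta .$$

By (F2), $f^*\mathbb V$ extends to $\mathbb P^1\setminus\Sigma(f)$. In a local coordinate, write its Higgs field on $\operatorname{Gr}_F$ as $\Theta\,dz$. The endomorphism $\Theta$ is holomorphic and nilpotent. By Griffiths's curvature formula [Gr], $\operatorname{Gr}_F$ has curvature $-[\Theta,\Theta^*]\,dz\wedge d\bar z$, and
$$f^*\omega=\tfrac{i}{2\pi}\|\Theta\|^2\,dz\wedge d\bar z.$$
Wherever $\Theta\ne0$, the curvature inequality for a holomorphic section gives
$$\partial_z\partial_{\bar z}\log\|\Theta\|^2\ \ge\ \frac{\langle[[\Theta,\Theta^*],\Theta],\Theta\rangle}{\|\Theta\|^2}\ =\ \frac{\|[\Theta,\Theta^*]\|^2}{\|\Theta\|^2}\ \ge\ \kappa\|\Theta\|^2 .$$
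So the pseudometric $2\kappa\|\Theta\|^2|dz|^2$ has curvature at most $-1$. By the Ahlfors–Schwarz lemma it is bounded by the hyperbolic metric of $\mathbb P^1\setminus\Sigma(f)$, whose area is $2\pi(s(f)-2)$. Hence
$$\int_Uf^*\omega\le\frac{s(f)-2}{\kappa}.\tag{1}$$

Let $Y_1\to Y$ be a connected finite étale cover trivializing $\mathbb V/3\mathbb V$. Choose a good compactification $X$ of $Y_1$ with a morphism $\rho:X\to\overline Y$ extending the cover. Its local monodromy is quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent. By (F4), for some $a\ge1$ the class $a\lambda-\rho^*L$ contains an effective divisor $B$.

Take $Z=\rho(B)\cap Y$. If $f(U)\not\subset Z$, a component of $U\times_YY_1$ gives a complete curve on which $B$ has nonnegative degree. Dividing by the degree of this component over $U$ yields $\deg\bar f^*L\le a\int_Uf^*\omega$. Now apply (1). ∎

## 4. Lifting to a cover forces few punctures

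Let $\overline Y$ be a good compactification of $Y$, of dimension $q\geq1$, with boundary $D$. Let $E$ be a component of $D$, let $E^\circ$ be its complement of the other components, and let $t\in\pi_1(Y)$ be a small loop around $E$. For a rational curve $f$ and $m\ge1$, put
$$N_{E,m}(f)=\#\{p\in\mathbb P^1:\ \bar f(p)\in E^\circ,\ \operatorname{ord}_p\bar f^*E=m\}.$$
Choose a divisor $L$ such that $L$ and $L+E$ are very ample.

**Lemma 4.1.** *For all integers $m,M\ge1$ there is an $\eta>0$ with the following property. Let $Y'\to Y$ be a connected finite étale cover such that $t^m$ fixes a proportion less than $\eta$ of a fibre. Then there is a proper closed subset $Z'\subset Y$ such that*
$$M\cdot N_{E,m}(f)\le\deg\bar f^*L$$
*for every rational curve $f$ that lifts to $Y'$ and is not contained in $Z'$.*

*Proof.* Let $\rho:X\to\overline Y$ be the normalization of $\overline Y$ in $Y'$. Write $\rho^*E=\sum r_FF$ as a sum of prime divisors.

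The divisors $F$ are pairwise disjoint. To see this, take a coordinate polydisc in which $D=\{z_1\cdots z_b=0\}$ and $E=\{z_1=0\}$. Each connected component of its preimage is a quotient of a Kummer cover $z_j=w_j^N$, $j\le b$. In that component, the preimage of $E$ is the image of $\{w_1=0\}$, and so is irreducible. The same description shows that $X$ is smooth over $E^\circ$.

It follows that
$$E'=\sum_{r_F\mid m}r_FF$$
is a Cartier divisor and that $\mathcal O(E')|_{E'}\cong\rho^*\mathcal O(E)|_{E'}$. Each $F$ accounts for $\deg(F/E)$ cycles of length $r_F$ in the action of $t$ on a fibre. Hence $\rho_*E'=\nu E$, where $\nu$ is the number of fixed points of $t^m$.

We look for a section of $k\rho^*L$ vanishing on $MkE'$. We have
$$h^0(X,k\rho^*L)=\deg\rho\cdot(L^q)\,\frac{k^q}{q!}+O(k^{q-1}).$$
Filtering by powers of the ideal of $E'$, the number of conditions is at most
$$\sum_{j=0}^{Mk-1}h^0\big(E',\rho^*(kL-jE)\big).$$
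The difference $(M+1)kL-(kL-jE)=(Mk-j)L+j(L+E)$ is globally generated. So the sum is at most
$$Mk\cdot h^0\big(E',(M+1)k\rho^*L\big)=\nu\,M(M+1)^{q-1}(L^{q-1}\cdot E)\,\frac{k^q}{(q-1)!}+O(k^{q-1}).$$
Set
$$\eta=\frac{(L^q)}{qM(M+1)^{q-1}(L^{q-1}\cdot E)}.$$
If $\nu<\eta\deg\rho$, then for large $k$ the class $k\rho^*L-MkE'$ contains an effective divisor $B$. Put $Z'=\rho(B)\cap Y$.

Suppose $f$ is not contained in $Z'$, and let $f':\mathbb P^1\to X$ extend a lift of $f$. Since $\deg f'^*B\ge0$, we have $\deg\bar f^*L\ge M\deg f'^*E'$. If $p$ is counted by $N_{E,m}(f)$, then $f'(p)$ is a smooth point of $X$ on a unique $F$, and $m=r_F\operatorname{ord}_pf'^*F$. Thus $r_F\mid m$, and $f'(p)\in E'$. Therefore $\deg f'^*E'\ge N_{E,m}(f)$. ∎

## 5. The main proposition

A sequence of curves in $Y$ is *generic* if each proper closed subset of $Y$ contains only finitely many of its terms. For a sequence $(f_i)$ we fix representatives $\Gamma_{f_i}\subset\Gamma$.

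**Proposition 5.1.** *Let $\mathbb V$ be a variation on a smooth variety $Y$ such that $\Gamma$ acts faithfully on $\mathfrak g$. Let $(f_i)$ be a generic sequence of rational curves with $\mathfrak g_{f_i}\ne0$. Let $H\subset\Pi$ be a closed subgroup. Suppose that every open subgroup of $\Pi$ containing $H$ contains $\Gamma_{f_i}$ for all large $i$.*

*Then $\operatorname{Lie}H$ contains a nonzero ideal of $\mathfrak g$.*

*Proof.* **Step 1: reduction to a generically immersive period map.** Let $Y\to P$ be as in (F3). Choose a smooth variety $Y^\flat$ whose function field is the algebraic closure of $\mathbb C(P)$ in $\mathbb C(Y)$. After shrinking, we have morphisms $Y\to Y^\flat\to P$. The second is quasi-finite, and the first is smooth and is a topological fibre bundle with connected fibres. Shrinking discards only finitely many $f_i$.

The period map is constant on each fibre of $Y\to Y^\flat$. The monodromy of a fibre thus preserves a lattice and a positive definite Hodge form, so it is a finite normal subgroup of $\Gamma$. Such a subgroup is centralized by a finite-index subgroup of $\Gamma$. It therefore acts trivially on $\mathfrak g$, and is trivial by hypothesis.

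So the local system descends to $Y^\flat$. The Hodge filtration is constant on fibres and descends too. Replace $Y$ by $Y^\flat$ and compose the $f_i$ with $Y\to Y^\flat$. The sequence remains generic, and all monodromy groups are unchanged. The period map is now generically immersive, and $\dim Y\geq1$ because $\mathfrak g\ne0$.

**Step 2: many punctures have the same type.** Write $s_i=s(f_i)$. Let $\overline Y$ be a good compactification with reduced boundary $D$. Call the pair $(\overline Y,m)$ *frequent* if
$$\limsup_{i\to\infty}\ \frac1{s_i}\,\#\{p\in\Sigma(f_i):\operatorname{ord}_p\bar f_i^*D=m\}>0 .$$
Every point of $\Sigma(f_i)$ maps into $D$, so necessarily $m\ge1$.

Frequent pairs exist. Choose an ample $L$ with $L-D$ ample. Proposition 3.1 gives $\deg\bar f_i^*D\le Cs_i$ for large $i$, so at least half the points of $\Sigma(f_i)$ have contact order at most $2C$.

Choose a frequent pair with $m$ minimal among all good compactifications. Let $D_1,D_2$ be distinct components of $D$, and blow up $D_1\cap D_2$. The new reduced boundary is the pullback of $D$ minus the exceptional divisor. The contact order therefore drops strictly at every point mapping to $D_1\cap D_2$. By minimality, only $o(s_i)$ points of $\Sigma(f_i)$ have contact order $m$ and map to $D_1\cap D_2$.

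Hence there are a component $E$ and a $\delta>0$ such that, for infinitely many $i$, at least $\delta s_i$ points of $\Sigma(f_i)$ are counted by $N_{E,m}(f_i)$. The local monodromy at these points is conjugate to the image $\tau\in\Gamma$ of $t^m$. In particular $\tau\ne1$.

Now choose $L$ on this $\overline Y$ as in Section 4, and apply Proposition 3.1 again. We obtain an integer $M$ such that
$$M\cdot N_{E,m}(f_i)>\deg\bar f_i^*L\qquad\text{for infinitely many }i.\tag{2}$$

**Step 3: $\tau$ has many fixed points on $\Pi/H$.** Let $\eta$ be given by Lemma 4.1 for $m$ and $M$. Let $Y_n\to Y$ be the connected finite étale cover with fibre $\Pi/H\Pi^{(n)}$. For fixed $n$, all but finitely many $f_i$ lift to $Y_n$. By Lemma 4.1, genericity and (2), $\tau$ fixes a proportion at least $\eta$ of the fibre.

This proportion is the normalized Haar measure of
$$\Omega_n=\{x\in\Pi:\ x^{-1}\tau x\in H\Pi^{(n)}\}.$$
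The sets $\Omega_n$ decrease to $\Omega=\{x\in\Pi:x^{-1}\tau x\in H\}$. So $\Omega$ has measure at least $\eta$.

**Step 4: construction of the ideal.** Since $H$ is an analytic subgroup, $\Omega$ is locally the zero set of finitely many convergent power series. The zero set of a nonzero convergent power series has measure zero. Hence $\Omega$ has nonempty interior, and this interior meets the dense subgroup $\Gamma$.

After conjugating $\tau$ in $\Gamma$, we may thus assume that $x^{-1}\tau x\in H$ for all $x$ in an open subgroup $\Pi'\subset\Pi$. Let $H'\subset H$ be the closed subgroup generated by these conjugates. It is normalized by $\Pi'$, so $\operatorname{Lie}H'$ is an ideal of $\mathfrak g_\ell$.

The map $x\mapsto x^{-1}\tau x\tau^{-1}$ sends $\Pi'$ into $H'$. Differentiating at $1$ gives
$$(\operatorname{Ad}\tau-1)\mathfrak g\subset\operatorname{Lie}H'.$$
The left side is a $\mathbb Q$-subspace of $\mathfrak g$. It is nonzero because $\tau\ne1$ and $\Gamma$ acts faithfully. The ideal it generates has the required property. ∎

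## 6. Proof of Theorem C

### 6.1. Rational curves

If either assertion failed for rational curves, there would be a sequence $(f_i)$ with the $\mathfrak g_{f_i}$ pairwise nonconjugate, or with $\Pi_{f_i}\not\supset\mathfrak g_{f_i}(i)$ for all $i\ge 2$. So it suffices to prove the following statement.

> Every sequence of rational curves in $S$ has a subsequence along which, after conjugation, $\mathfrak g_{f_i}=\mathfrak a$ and $\Pi_{f_i}\supset\mathfrak a(n)$ for a fixed $\mathfrak a$ and $n$.

Choose a minimal closed subset of $S$ containing infinitely many of the curves. It is irreducible, and these curves give a generic sequence in its smooth locus $Y$. In the rest of this subsection, $\Gamma,\mathfrak g,\Pi$ refer to $\mathbb V|_Y$.

Pass to a subsequence such that the ideal $\mathfrak a\subset\mathfrak g$ generated by $\mathfrak g_{f_i}$ is independent of $i$. By a diagonal argument, we may also assume that for each $n$ the image of $\Gamma_{f_i}$ in $\Pi/\Pi^{(n)}$ is eventually constant. The inverse limit of these eventual images is a closed subgroup $H\subset\Pi$. For each $n$,
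$$\Pi_{f_i}\Pi^{(n)}=H\Pi^{(n)}\qquad\text{for all large }i.\tag{3}$$

For $n\ge2$, the logarithm of an element of $\Pi_{f_i}\cap\Pi^{(n)}$ lies in $\operatorname{Lie}\Pi_{f_i}\subset\mathfrak a_\ell$. Thus
$$\Pi_{f_i}\cap\Pi^{(n)}\subset\mathfrak a(n).\tag{4}$$
By (3), every element of $H\cap\Pi^{(n)}$ is a limit of such elements. So $\operatorname{Lie}H\subset\mathfrak a_\ell$.

**Claim.** $\operatorname{Lie}H=\mathfrak a_\ell$.

Let $\mathfrak b$ be the largest ideal of $\mathfrak g$ contained in $\operatorname{Lie}H$. Then $\mathfrak b\subset\mathfrak a$. Suppose that $\mathfrak b\ne\mathfrak a$.

The group $\Gamma$ permutes the finitely many ideals of $\mathfrak g$, and this action extends continuously to $\Pi$. Each $\Gamma_{f_i}$ stabilizes $\mathfrak a$, so $H$ does too, by (3). The group $H$ stabilizes $\mathfrak b$ by maximality. The common stabilizer of $\mathfrak a$ and $\mathfrak b$ is open, so by (3) it contains $\Gamma_{f_i}$ for large $i$. These $f_i$ lift, with the same monodromy groups, to a generic sequence in the corresponding finite étale cover $Y^*\to Y$.

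By (F1), $\mathfrak w=\mathfrak a/\mathfrak b$ defines a variation on $Y^*$, whose lattice is the image of $\mathfrak a\cap\operatorname{End}V$. We check the hypotheses of Proposition 5.1 for it.

- Its monodromy group consists of automorphisms of the semisimple Lie algebra $\mathfrak w$, and its monodromy Lie algebra is $\operatorname{ad}\mathfrak w\cong\mathfrak w$. So the adjoint action is faithful.
- Each lifted curve has nonzero monodromy Lie algebra, because $\mathfrak g_{f_i}\subset\mathfrak a$ and $\mathfrak g_{f_i}\not\subset\mathfrak b$.
- By (3), the hypothesis on open subgroups holds for the image of $H$. This image has Lie algebra $(\operatorname{Lie}H)/\mathfrak b_\ell$.

The proposition gives a nonzero ideal of $\mathfrak w$ inside $(\operatorname{Lie}H)/\mathfrak b_\ell$. Its preimage in $\mathfrak a$ is an ideal of $\mathfrak g$, since $\mathfrak g$ is semisimple. This preimage lies in $\operatorname{Lie}H$ and strictly contains $\mathfrak b$. The contradiction proves the claim.

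It follows that $H\supset\mathfrak a(n)$ for some $n\ge2$. Take $i$ so large that (3) holds at level $n+1$. For each $\xi\in\mathfrak a^\circ$ there is then an $x\in\Pi_{f_i}$ with $x\equiv1+\ell^n\xi\pmod{\ell^{n+1}}$. By (4), $x\in\mathfrak a(n)$. For every $j\ge n$,
$$x^{\ell^{j-n}}\equiv1+\ell^j\xi\pmod{\ell^{j+1}}.$$
So $\Pi_{f_i}\cap\mathfrak a(j)$ surjects onto $\mathfrak a(j)/\mathfrak a(j+1)$ for all $j\ge n$. Since $\Pi_{f_i}$ is closed, successive approximation gives $\Pi_{f_i}\supset\mathfrak a(n)$. Taking Lie algebras gives $\mathfrak g_{f_i}=\mathfrak a$. This proves Theorem C for rational curves, for every $S$ and $\mathbb V$.

### 6.2. Bounded gonality

We use symmetric powers, as in [BT1]. Fix $e\le d$, and let $\operatorname{Conf}_e\subset\mathbb A^e$ be the set of tuples with distinct entries. The symmetric group $\mathfrak S_e$ acts freely on $S''=S^e\times\operatorname{Conf}_e$. The variation $\bigoplus_j\operatorname{pr}_j^*\mathbb V$ descends to the smooth variety $S'=S''/\mathfrak S_e$. The monodromy group on $S''$ is $\Gamma^e$, and it has finite index in the monodromy group on $S'$.

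Let $f:U\to S$ be a morphism from a curve of gonality $e$. After shrinking $U$, there is a finite étale map $U\to U_0\subset\mathbb P^1$ of degree $e$. By the primitive element theorem, we may also assume that some regular function $y$ on $U$ is injective on each fibre.

Let $U''$ be a connected component of the curve of ordered fibres $(u_1,\dots,u_e)$. It is Galois over $U_0$, of degree dividing $e!$. The morphism
$$f'':U''\to S'',\qquad (u_j)_j\mapsto\big((f(u_j))_j,(y(u_j))_j\big)$$
descends to a rational curve $f':U_0\to S'$.

The subgroup $\Gamma_{f''}\subset\Gamma_{f'}$ is normal, of index dividing $e!$. By §6.1, the algebras $\mathfrak g_{f''}=\mathfrak g_{f'}$ fall into finitely many $\Gamma^e$-conjugacy classes. Taking $e!$-th powers also gives $\Pi_{f''}\supset\mathfrak g_{f''}(n')$ for a uniform $n'$.

The first projection of $\Gamma_{f''}$ has finite index in $\Gamma_f$. So $\mathfrak g_f=\operatorname{pr}_1(\mathfrak g_{f''})$, which proves (1). For each of finitely many representatives $\mathfrak h$ of the classes of $\mathfrak g_{f''}$, the group $\operatorname{pr}_1(\mathfrak h(n'))$ contains $(\operatorname{pr}_1\mathfrak h)(n)$ for some $n$. This proves (2). ∎

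## 7. Proof of Theorem A

**Lemma 7.1.** *If $A$ is nonunitary, then $\operatorname{Hom}_K(A,A')=\operatorname{Hom}_\pi(V_A,V_{A'})$ for every $A'$. If each $K$-simple factor of $A$ has a place that is not of potentially good reduction, then $A$ is nonunitary.*

*Proof.* This is standard; compare [De1, §4.4]. Let $\psi\in\operatorname{Hom}_\pi(V_A,V_{A'})$. By (F1), its components of types $(1,-1)$ and $(-1,1)$ are flat. The image of each is a complex local system contained in a single Hodge summand. The polarization is definite on it, so it is unitary. By semisimplicity it is isomorphic to a subrepresentation of $V_A\otimes\mathbb C$, so it is zero. Thus $\psi$ has type $(0,0)$, and (F5) applies.

For the second assertion we may assume that $A$ is simple. A power of some local monodromy is unipotent with logarithm $N\neq0$. The conjugates of $N$ span a $\Gamma$-stable ideal of $\mathfrak g$. The vectors it kills form a proper subvariation, which is zero by simplicity and (F5). But this ideal kills every unitary subrepresentation. ∎

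We use four classical results.

- The abelian variety $(A\times A^\vee)^4$ has a principal polarization over $K$ [Za].
- An arithmetic group has finitely many conjugacy classes of finite subgroups [PR, Theorem 4.3].
- An order in a semisimple $\mathbb Q$-algebra has finitely many isomorphism classes of lattices of bounded rank (Jordan–Zassenhaus) [Re, §26].
- Every lattice over a maximal order in such an algebra is projective [Re, §21].

By (F1), all the rings $\operatorname{End}_\pi(\cdot)$ below are orders in semisimple $\mathbb Q$-algebras. All finite lists and constants depend only on $g,d$. At the end, take $c$ to be a common multiple of the constants obtained.

**Proof of (3).** Put $B=(A\times A^\vee)^4$. The extension $K(B[3])/K$ has bounded degree. Let $\pi'\subset\pi$ be the corresponding normal subgroup. Over this extension, $B$ defines a morphism $f$ from a curve of bounded gonality to the fine moduli space of principally polarized abelian varieties of dimension $8\dim A$ with level-$3$ structure.

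Each $\gamma\in\Gamma_f$ is congruent to $1$ modulo $3$. So it is the $3$-adic exponential of an element of $\mathfrak g_f\otimes\mathbb Q_3$. Consequently $R_1=\operatorname{End}_{\pi'}(V_B)$ is exactly the commutant of $\mathfrak g_f$ in $\operatorname{End}(V_B)$. By Theorem C(1), $R_1$ lies in a finite list.

The ring $R=\operatorname{End}_\pi(V_B)$ is the fixed ring of a finite subgroup of the arithmetic group $\operatorname{Aut}(R_1)$. So $R$ also lies in a finite list.

Finally, let $\varepsilon\in R$ be the projection onto one factor $V_A$. Then
$$\operatorname{End}_\pi(V_A)=\varepsilon R\varepsilon=\operatorname{End}_R(\varepsilon R).$$
By Jordan–Zassenhaus there are finitely many possibilities for the right module $\varepsilon R$. This proves the first assertion, and Lemma 7.1 gives the second.

**Proof of (1).** Consider the $\pi$-stable sublattice of finite index
$$\Lambda=\{(v,v')\in V_A\oplus V_{A'}:\ \varphi(v\bmod n)=v'\bmod n\}.$$
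By (F5), $\Lambda=V_{A''}$ for an abelian variety $A''/K$ of dimension at most $2g$. By (3), the ring $R=\operatorname{End}_\pi(\Lambda)$ lies in a finite list that is *independent of $n$ and $\varphi$*. Hence there is a uniform integer $c\geq 1$ such that $cR'\subset R$ for some maximal order $R'\supset R$.

The first projection $\Lambda\to V_A$ is surjective. Let $\Lambda_0$ be its kernel, and put
$$I=\{r\in R':\ r\Lambda_{\mathbb Q}\subset\Lambda_{0,\mathbb Q}\}.$$
This is a right ideal of $R'$. The quotient $R'/I$ is torsion-free, hence projective. So $I=\varepsilon R'$ for an idempotent $\varepsilon$. The ideal $I$ contains a nonzero multiple of $(v,v')\mapsto(0,v')$, so the image of $\varepsilon$ is all of $\Lambda_{0,\mathbb Q}$.

The element $c(1-\varepsilon)$ lies in $R$ and kills $\Lambda_0$. It therefore induces a $\pi$-equivariant map $V_A\to\Lambda$ of the form $v\mapsto(cv,\psi(v))$. By the definition of $\Lambda$, we have $\psi\equiv c\varphi\pmod n$.

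**Proof of (2).** Let $\varphi$ be an isomorphism, and take $\psi$ as in (1). Since $n>c$, some prime $p$ satisfies $v_p(n)>v_p(c)=:a$. Then $p^{-a}\psi$ is integral, and modulo $p$ it is a unit multiple of $\varphi$. So $\psi\otimes\mathbb Q$ is an isomorphism. If $A$ is nonunitary, then $\psi$ is a $K$-isogeny by Lemma 7.1.

**Proof of (4).** Let $R=\operatorname{End}_\pi(V_A\oplus V_{A'})$, and let $\varepsilon,\varepsilon'\in R$ be the two projections. We have
$$\operatorname{Hom}_R(\varepsilon R,\varepsilon'R)=\varepsilon'R\varepsilon=\operatorname{Hom}_\pi(V_A,V_{A'}).$$
The same holds in the other direction, compatibly with composition.

By (3) and Jordan–Zassenhaus, the triple $(R,\varepsilon R,\varepsilon'R)$ has finitely many possible isomorphism types. Since $A$ and $A'$ are isogenous, the two modules are isomorphic over $\mathbb Q$. So there are $\pi$-equivariant maps $\alpha:V_A\to V_{A'}$ and $\beta:V_{A'}\to V_A$ such that $\beta\alpha$ is multiplication by a bounded positive integer $N$. By Lemma 7.1, $\alpha$ is a $K$-isogeny, and its degree divides $N^{2g}$. ∎

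## 8. Proof of Theorem B

Put $N=\operatorname{NS}(X_{\overline K})$, a lattice of rank at most $20$. The Galois group acts on $N$ through a finite group, whose order is bounded by Minkowski's theorem. After an extension of bounded degree, we may assume that the action is trivial.

Spread $X$ out to a smooth projective family over a curve $U$. For very general $u\in U$, we identify $N$ with $\operatorname{NS}(X_u)$. Let $T$ be its orthogonal complement in the unimodular lattice $H^2(X_u,\mathbb Z)$. Then $T^\vee/T\cong N^\vee/N$ equivariantly. Hence $|\operatorname{disc}T|=|\operatorname{disc}N|$, and monodromy acts trivially on $T^\vee/T$.

The lattice $T$ is even, of signature $(2,r)$ with $r\le19$. By [Ni, Theorem 1.12.4], it embeds primitively in the even unimodular lattice $\Lambda$ of signature $(2,42)$. Since monodromy is trivial on $T^\vee/T$, it extends to $\Lambda$, acting as the identity on the orthogonal complement $T^\perp\subset\Lambda$. Declaring $T^\perp$ to have type $(1,1)$ gives a polarized variation with fibre $\Lambda$ and $h^{2,0}=1$.

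Pass to the cover of $U$, of bounded degree, that trivializes $\Lambda/3\Lambda$. The period map now takes values in the level-$3$ arithmetic quotient of the Hermitian period domain of $\Lambda$. This quotient is independent of $X$. It is smooth and quasi-projective, with finitely many components, and carries a tautological variation. The period map $f$ is algebraic by Borel's theorem [Bo]. So Theorem C(1) leaves finitely many possibilities for $\mathfrak g_f$ up to isometries of $\Lambda$.

At a very general point, the Hodge structure $T_{\mathbb Q}$ is irreducible. By (F1), its subspace killed by $\mathfrak g_f$ is either zero or everything. In the second case the monodromy is finite, and the period map is constant by (F1). The Torelli theorem would then make $X$ isotrivial.

So the vectors of $\Lambda$ killed by $\mathfrak g_f$ form exactly $T^\perp$. Thus $\mathfrak g_f$ determines the primitive sublattice $T$, and $|\operatorname{disc}N|=|\operatorname{disc}T|$ is bounded in terms of $d$. There are only finitely many nondegenerate integral lattices of bounded rank and discriminant. ∎
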